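\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Topological minimal self-joinings of order three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorphism has $n$-fold topological minimal self-joinings if every $n$-tuple of points from different orbits has a dense orbit in the product. King showed in 1990 that an infinite system can have this property for $n=2$, and never has it for $n=4$. We settle the remaining case: $n=3$ is possible, and every aperiodic ergodic system of zero entropy has a strictly ergodic model with this property. By the same method, a countably infinite group has a faithful action in which every pair of distinct points has a dense orbit if and only if it is ICC.
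\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be a homeomorphism of an infinite compact metric space $X$. The system $(X,\sigma)$ has \emph{$n$-fold topological minimal self-joinings} if, whenever $x_1,\ldots,x_n$ lie in $n$ different orbits, the set $\{(\sigma^tx_1,\ldots,\sigma^tx_n):t\in\Z\}$ is dense in $X^n$. For $n=2$ the system is also called \emph{doubly minimal}. The notion goes back to del Junco~\cite{delJunco}, who was looking for a topological counterpart of Rudolph's minimal self-joinings~\cite{Rudolph}. King~\cite{King} built the first doubly minimal system. He also showed that the $2$-fold property does not imply the $3$-fold one, and that no system has the $4$-fold property. Weiss~\cite{Weiss} then proved that doubly minimal systems have zero entropy, and that every aperiodic ergodic system of zero entropy has a uniquely ergodic, doubly minimal model. More recent work concerns actions of other groups~\cite{KS,KKL}. To our knowledge, it has remained open whether any homeomorphism has the $3$-fold property.

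We show that such homeomorphisms exist, and that they are as plentiful as doubly minimal ones. Recall that a system is \emph{strictly ergodic} if it is minimal and has only one invariant probability measure.

\begin{maintheorem}\label{thm:main}
Let $S$ be an invertible, ergodic, measure preserving transformation of a non-atomic standard probability space $(\Omega,\mu)$, with zero entropy. Then $(\Omega,\mu,S)$ is isomorphic to a strictly ergodic shift $X\subset\{0,1\}^\Z$ that has $3$-fold topological minimal self-joinings.
\end{maintheorem}

For instance, an irrational rotation has such a model. By the results quoted above, one can neither replace $3$ by $4$ nor drop the assumption on the entropy.

The method comes from the work of Frisch, Tamuz and Vahidi Ferdowsi on strong amenability~\cite{FTV}. To make every two configurations of a shift meet, they fill large blocks with a random pattern. A given relative position of two blocks fails with exponentially small probability, while there are only polynomially many relative positions. They then plant these blocks sparsely in a given strongly irreducible shift. We use the same scheme to control several points at once. Zero entropy lets the union bound absorb all the column names of a Rokhlin tower. Randomness alone cannot handle three points, and the new ingredient is a long \emph{connector} between consecutive blocks. It separates the places where two points can begin to agree from the places where they can stop.

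Random block constructions in ergodic theory go back to Ornstein~\cite{Ornstein}. Building a model by repeatedly repainting towers is the standard approach to theorems of Jewett--Krieger type; see, e.g., \cite{Lehrer,Weiss}.

\subsection*{Higher orders, powers, and ICC groups}
In our models, King's obstruction to the $4$-fold property is confined to a null set of points. Moreover, different coordinates may move at different speeds. A shift is \emph{topologically mixing of all orders} if, for any non-empty open sets $U_1,\ldots,U_n$, the set $\bigcap_i\sigma^{-k_i}U_i$ is non-empty once the $k_i$ are pairwise far enough apart.

\begin{maintheorem}\label{thm:orders}
The shift $X$ of Theorem~\ref{thm:main} can be chosen to be topologically mixing of all orders, and to contain an invariant Borel null set $N$ with the following property. Let $a_1,\ldots,a_n$ be non-zero integers and let $x_1,\ldots,x_n\in X$. Suppose that
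\begin{enumerate}
\item $x_i$ and $x_{i'}$ lie in different orbits whenever $i\neq i'$ and $a_i=a_{i'}$;
\item the set $I=\{i: x_i\in N \text{ and } a_i=a_{i'}\text{ for some } i'\neq i\}$ has at most three elements.
\end{enumerate}
Then $\{(\sigma^{a_1t}x_1,\ldots,\sigma^{a_nt}x_n):t\in\Z\}$ is dense in $X^n$.
\end{maintheorem}

Thus any number of points of $X\setminus N$ from different orbits have a dense joint orbit, and $\sigma^{a_1}\times\cdots\times\sigma^{a_n}$ is minimal when the $a_i$ are distinct.

A group is \emph{ICC} if the conjugacy class of every non-trivial element is infinite. For such groups, pairs of points from the same orbit need not be excluded.

\begin{maintheorem}\label{thm:icc}
A countably infinite group is ICC if and only if it has a faithful action on a compact metrizable space $X$ in which every pair of distinct points has a dense orbit in $X\times X$. The action can be taken to be a shift over a finite alphabet.
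\end{maintheorem}

Such an action is minimal and proximal, and each of its factor maps is injective or constant. Faithful minimal proximal actions of ICC groups were constructed in~\cite{FTV}, and free ones in~\cite{GTWZ}. We do not know which ICC groups admit the analogue of Theorem~\ref{thm:icc} for triples.

\section{Overview of the proofs}

Fix $(\Omega,\mu,S)$ as in Theorem~\ref{thm:main}, and let $A=\{0,1\}$. The shift map on $A^\Z$ is $(\sigma x)(t)=x(t+1)$. Intervals are intervals of integers, and the letters of a word are numbered from $0$. A word $w$ \emph{occurs at $k$} in $x$ if $x(k+i)=w(i)$ for $0\le i<|w|$.

For a measurable $f\colon\Omega\to A$, the \emph{$f$-name} of $\omega$ is $\hat f(\omega)=(f(S^t\omega))_{t\in\Z}$. Since the entropy is less than $\log 2$, Krieger's generator theorem~\cite{Krieger} provides an $f_1\colon\Omega\to A$ whose names generate the $\sigma$-algebra of $\Omega$, modulo null sets. We fix this $f_1$.

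\subsection{Approximation by strongly irreducible shifts}
The shift $X$ will be a decreasing intersection of shifts of the following kind. A \emph{code} is a finite set $\cW$ of non-empty words whose lengths have greatest common divisor $1$. We write $\cW^*$ for the set of finite concatenations of words from $\cW$, and $T(\cW)$ for the shift formed by the bi-infinite concatenations.

\begin{definition}
Let $L$ be a set of words of length $j$, and let $K\ge0$. A shift $T$ is \emph{$(L,K)$-mixing} if the following holds. For all $n\le j+1$, all $w_1,\ldots,w_n\in L$, and all integers $k_1,\ldots,k_n$ with $|k_i-k_{i'}|>K$ for $i\ne i'$, there is a point of $T$ in which each $w_i$ occurs at $k_i$.
\end{definition}

\begin{claim}\label{clm:glue}
For every code $\cW$ there is an integer $D\ge1$ with the following properties.
\begin{enumerate}
\item If $x\in T(\cW)$ and $J$ is a finite interval with $|J|>2D$, then some word of length $|J|$ in $\cW^*$ agrees with $x|_J$, except possibly in the first $D$ and the last $D$ places.
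\item If $L$ is the set of words of length $j$ that occur in $T(\cW)$, then $T(\cW)$ is $(L,j+2D)$-mixing.
\end{enumerate}
\end{claim}

Once a pair $(L,K)$ has been obtained in this way, we will keep $(L,K)$-mixing at all later stages. This is a condition on arbitrarily large gaps. For this reason we use an explicit induction in place of the Baire category argument of~\cite{FTV}.

\subsection{A toy example}
We first explain informally why three points are harder than two. Let $u$ and $v$ be long, independent random words. Consider three concatenations of $u$ and $v$ that look as follows near the origin, which is marked by a bar:
\[
x=\cdots v\,|\,u\cdots,\qquad y=\cdots u\,|\,u\cdots,\qquad z=\cdots u\,|\,v\cdots.
\]
Each pair of these points looks independent on one side of the origin. The triple does so on neither side, since $y$ agrees with $z$ on the left and with $x$ on the right. If this picture recurs at every scale, the orbit of $(x,y,z)$ is not dense.

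The trouble is that one place in $y$ serves both as the beginning of an agreement and as the end of one. So insert a fixed long word $C$ between every two consecutive words. An agreement on $u$ or on $v$ now extends over the two neighboring copies of $C$. Agreements therefore begin at left ends of copies of $C$ and stop at right ends, and a single point cannot have both kinds of end near the origin. Any two pairs in a triple have a point in common, so one side of the origin is free of agreements. Among four points there are disjoint pairs, and the argument breaks down, as it must by King's theorem.

\subsection{Independent pieces}
In this subsection we fix $m\ge1$ and, for $1\le j\le m$, a set $L_j$ of words of length $j$ and an integer $K_j\ge0$. We assume that $L_1=A$ and $K_1=0$.

\begin{definition}\label{def:family}
A \emph{family of pieces} over a code $\cW$ consists of integers $b$ and $h$, a finite set $\Lambda$, and words $P_\alpha\in\cW^*$ indexed by $\alpha\in\Lambda\sqcup\{*\}$, such that
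\begin{enumerate}
\item $b\ge1000m^3$ and $h\ge\max\{4(m+1),2^m\}\,b$;
\item the \emph{connector} $C=P_*$ has length $b$;
\item for each $\alpha\in\Lambda$ the word $CP_\alpha$ has length $h$ or $h+1$. Length $h$ occurs for at least $m+1$ indices, and length $h+1$ for at least one.
\end{enumerate}
The words $P_\alpha$ with $\alpha\in\Lambda$ are called \emph{bodies}. We put $\cW'=\{CP_\alpha:\alpha\in\Lambda\}$ and $\tau=\lfloor b/(400m^2)\rfloor$.
\end{definition}

Then $\cW'$ is a code and $T(\cW')\subseteq T(\cW)$. A \emph{parsing} of a point of $T(\cW')$ is a decomposition $\cdots CP_\alpha CP_\beta\cdots$ of it into pieces, with the indices recorded. A position at which a piece starts is a \emph{cut}. The cut is \emph{opening} if that piece is a connector, and \emph{closing} if it is a body. Distinct cuts are at least $b$ apart.

\begin{definition}\label{def:indep}
A family of pieces is \emph{$m$-independent} if the following holds. Let $j\le m$ and $n\le j+1$. For $1\le i\le n$ let $w_i\in L_j$, let $\alpha_i\in\Lambda\sqcup\{*\}$, and let $a_i,q_i$ be integers with $0<|a_i|\le m$. Suppose that
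\begin{enumerate}
\item[(a)] $q_i+a_it+[0,j)\subseteq[0,|P_{\alpha_i}|)$ for all $i$ and all $0\le t<\tau$;
\item[(b)] $|q_i-q_{i'}|>K_j$ whenever $i\ne i'$, $\alpha_i=\alpha_{i'}$ and $a_i=a_{i'}$.
\end{enumerate}
Then there is a $t$ with $0\le t<\tau$ such that, for every $i$, the word $w_i$ occurs at $q_i+a_it$ in $P_{\alpha_i}$.
\end{definition}

This property plays the role of the witness property in~\cite{FTV}. It has the following consequences.

\begin{proposition}\label{prop:conseq}
For an $m$-independent family of pieces:
\begin{enumerate}
\item every word of $L_m$ occurs in $C$;
\item $T(\cW')$ is $(L_j,K_j)$-mixing for all $j\le m$;
\item every point of $T(\cW')$ has a unique parsing, and the parsing depends continuously on the point.
\end{enumerate}
\end{proposition}

The next proposition is the probabilistic step. Its proof is where zero entropy is needed.

\begin{proposition}\label{prop:step}
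Let $\cW$ be a code such that $T(\cW)$ is $(L_j,K_j)$-mixing for all $j\le m$. Let $f\colon\Omega\to A$ be measurable, with almost all $f$-names in $T(\cW)$, and let $0<\delta<1$. Then there are an $m$-independent family of pieces over $\cW$ and a measurable $f'\colon\Omega\to A$ such that:
\begin{enumerate}
\item almost all $f'$-names lie in $T(\cW')$, and $\mu(f'\ne f)\le7\delta$;
\item for every word $u$ with $|u|\le m$ there is a number $\nu(u)$ such that every invariant probability measure on $T(\cW')$ gives the cylinder of $u$ a mass within $10m\delta$ of $\nu(u)$;
\item there are an integer $r\ge0$ and a map $\Phi\colon A^{[-r,r]}\to A$ such that $f_1(\omega)=\Phi(\hat{f'}(\omega)|_{[-r,r]})$ outside a set of measure at most $2\delta$.
\end{enumerate}
\end{proposition}

\subsection{The limit shift}\label{sec:limit}
Start with $\cW_1=A$, $L_1=A$, $K_1=0$, $\delta_1=1/20$, and the generator $f_1$. The shift $T(\cW_1)=A^\Z$ is $(L_1,K_1)$-mixing.

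At stage $m$, apply Proposition~\ref{prop:step} to $\cW_m$, $f_m$ and $\delta_m$. We obtain an $m$-independent family with parameters $b_m$ and $h_m$, a code $\cW_{m+1}=\cW_m'$, a map $f_{m+1}=f_m'$, and a map $\Phi_m$ of radius $r_m$. Put
\[
\delta_{m+1}=\frac{\delta_m}{20(2r_m+1)}.
\]
Let $L_{m+1}$ be the set of words of length $m+1$ that occur in $T(\cW_{m+1})$. By Claim~\ref{clm:glue} we can choose $K_{m+1}$ so that this shift is $(L_{m+1},K_{m+1})$-mixing. By Proposition~\ref{prop:conseq} it is also $(L_j,K_j)$-mixing for $j\le m$, so the induction can continue.

Define
\[
X=\bigcap_m T(\cW_m).
\]
Each point of $X$ has an \emph{$m$-th parsing}, into the pieces built at stage $m$. Let $E_m$ be the set of points of $X$ whose $m$-th parsing has a cut in $[-b_m/4,b_m/4]$. This set is clopen in $X$. Let $N$ be the union of all translates of $\limsup_mE_m$.

The following proposition makes the toy example rigorous.

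\begin{proposition}\label{prop:dense}
Let $a_1,\ldots,a_n$ and $x_1,\ldots,x_n$ satisfy conditions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:orders}. Let $j\ge n$, and let $w_1,\ldots,w_n\in L_j$. Then there is a $t\in\Z$ such that, for every $i$, the word $w_i$ occurs at $a_it-\lfloor j/2\rfloor$ in $x_i$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:orders}]
Every word of length $m$ that occurs in $X$ belongs to $L_m$. By Proposition~\ref{prop:conseq}(1), it occurs with bounded gaps in every point of $X$. Hence $X$ is minimal. By compactness, $X$ is $(L_j,K_j)$-mixing for every $j$, and so it is topologically mixing of all orders. Since $m\delta_m\to0$, Proposition~\ref{prop:step}(2) shows that all invariant probability measures on $X$ coincide.

The $\delta_m$ are summable, so by the Borel--Cantelli lemma the maps $f_m$ converge almost everywhere to a map $f$. Almost all $f$-names lie in each of the closed sets $T(\cW_m)$, and hence in $X$. We have $\mu(f\ne f_{m+1})\le7\sum_{k>m}\delta_k\le8\delta_{m+1}$. Therefore the $f$-name and the $f_{m+1}$-name agree on $[-r_m,r_m]$ outside a set of measure at most $\delta_m$. By Proposition~\ref{prop:step}(3),
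\[
f_1(\omega)=\Phi_m\big(\hat f(\omega)|_{[-r_m,r_m]}\big)
\]
outside a set of measure at most $3\delta_m$. Thus $f_1$ is measurable with respect to $\hat f$, modulo null sets. As $f_1$ is a generator, $\hat f$ is an isomorphism between $(\Omega,\mu,S)$ and $X$ with its invariant measure. In particular, $X$ is infinite.

The cuts of an $m$-th parsing have upper density at most $2/h_m$. So $E_m$ has measure at most $(b_m/2+1)\cdot2/h_m\le2^{1-m}$, and $N$ is a null set.

The density statement of Theorem~\ref{thm:orders} now follows from Proposition~\ref{prop:dense}. When $n\le3$, condition (2) holds automatically. Taking all $a_i=1$ gives Theorem~\ref{thm:main}.
\end{proof}

\subsection{ICC groups}
Let $G$ be a countably infinite group. It acts on configurations by $(gp)(k)=p(g^{-1}k)$. For a finite symmetric set $F\subset G$, we call $g$ and $g'$ \emph{$F$-close} if $g^{-1}g'\in F$.

Let $Z\subseteq Z'$ be finite symmetric sets that contain the identity $e$. Given $p\colon G\to\{0,1,\ldots,|Z'|\}$, we call $c$ a \emph{center} if $p(c)\ne0$, and we call $p(c)$ its \emph{label}. The map $p$ is a \emph{labeled packing} if distinct centers are never $Z$-close, and distinct $Z'$-close centers have different labels. It is \emph{saturated} if every element of $G$ is $Z$-close to a center. The saturated labeled packings form a shift, which we denote by $\cP(Z,Z')$. It is non-empty, since centers and labels can be chosen greedily along an enumeration of $G$.

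\begin{proposition}\label{prop:icc}
Let $G$ be ICC, let $\cP=\cP(Z,Z')$, and let $W\subset G$ be finite. Then there are a finite symmetric set $Y\supseteq W\cup\{e\}$ and a continuous equivariant map $\psi\colon\cP(Y^{22},Y^{50})\to\cP$ with the following property. For all $p\ne p'$ in the domain of $\psi$ and all $x,x'\in\cP$, there is a $k\in G$ such that, on $W$, the configuration $k^{-1}\psi(p)$ agrees with $x$ and $k^{-1}\psi(p')$ agrees with $x'$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:icc}]
Suppose that $G$ has an action as in the statement, and that some $g\ne e$ has finitely many conjugates. Choose $x$ with $gx\ne x$. The orbit of $(x,gx)$ lies in the union of the graphs of these conjugates, which is a closed set. Hence $X\times X$ is a finite union of graphs, and $X$ is finite. This is impossible for a faithful action of an infinite group.

Conversely, let $G=\{g_1,g_2,\ldots\}$ be ICC, and let $\cP_1=\cP(Z,Z)$ for some $Z\ne\{e\}$. Suppose that we have constructed maps $\cP_m\to\cdots\to\cP_1$. Choose a finite set $W_m\supseteq\{g_1,\ldots,g_m\}$ such that the restriction of a point of $\cP_m$ to $W_m$ determines its images in $\cP_1,\ldots,\cP_m$ on $\{g_1,\ldots,g_m\}$. Proposition~\ref{prop:icc}, applied to $\cP_m$ and $W_m$, gives the next map $\cP_{m+1}\to\cP_m$. Let $X$ be the inverse limit.

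Two distinct points of $X$ have distinct coordinates in $\cP_{m+1}$ for all large $m$. They can therefore be moved simultaneously to any two prescribed $W_m$-patterns of $\cP_m$. By the choice of the sets $W_m$, their joint orbit is dense.

Let $g_m\ne e$, and choose $x\in X$ whose coordinate in $\cP_{m+1}$ has a center at $e$. This coordinate has no center at $g_m$, so $g_mx\ne x$. Thus the action is faithful.

Finally, the pairs of points with the same coordinate in $\cP_1$ form a closed invariant subset of $X\times X$. It is a proper subset, because no configuration in $\cP_1$ is constant. So it contains no pair of distinct points, and $X$ embeds in $\cP_1$.
\end{proof}

\section{Proofs}

\subsection{Proof of Claim~\ref{clm:glue}}
Let $D_0$ be such that every integer at least $D_0$ is the length of a word in $\cW^*$. Let $D=D_0+\max_{w\in\cW}|w|$.

For (1), write $x$ as a concatenation of words from $\cW$, and let $J_0$ be $J$ without its first $D$ and last $D$ places. The words that meet $J_0$ cover a subinterval of $J$ and leave at least $D_0$ places uncovered at each end. Fill each of these two gaps with a word from $\cW^*$.

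For (2), assume that $k_1<\cdots<k_n$, and put $k_{n+1}=k_n+j+2D$. Apply (1) to the interval $[k_i-D,k_{i+1}-D)$ and a point in which $w_i$ occurs at $k_i$. Concatenate the $n$ resulting words, and extend the result to a point of $T(\cW)$. \qed

\subsection{Proof of Proposition~\ref{prop:conseq}}
For (1), apply Definition~\ref{def:indep} with $j=m$, $n=1$, $\alpha_1=*$, $a_1=1$ and $q_1=0$. Condition (a) holds because $\tau+m\le b$.

For (2), let $w_i$ and $k_i$ be as in the definition of $(L_j,K_j)$-mixing. We will use only words $CP_\alpha$ of length $h$, with the connectors starting at the multiples of $h$. For each $i$, the times $t$ at which the window $k_i+t+[0,j)$ meets a connector form an arc of at most $b+m$ residues modulo $h$. There are at most $m+1$ such arcs, and
\[
\frac{h-(m+1)(b+m)}{m+1}\ge3b-m\ge\tau.
\]
Hence there are $\tau$ consecutive times during which every window stays inside a single body. At most $m+1$ bodies are visited, so we can give them distinct indices. Choose the other bodies arbitrarily.

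If two windows now lie in pieces with the same index, then they lie in the same body, at distance $|k_i-k_{i'}|>K_j$. So Definition~\ref{def:indep} applies, with all $a_i=1$. It gives a $t$ such that each $w_i$ occurs at $k_i+t$. Shifting by $t$ gives the required point.

For (3), suppose that $x$ has two parsings, and consider a piece of the first. Since cuts are at least $b$ apart, it overlaps some piece of the second in at least $b/2\ge\tau$ consecutive places. Suppose that these two pieces differ in index or in starting position. Apply Definition~\ref{def:indep} with $j=1$, $n=2$, $a_1=a_2=1$, $w_1=0$ and $w_2=1$. Condition (b) holds because $K_1=0$. We get a place at which $x$ equals both $0$ and $1$, which is absurd. So the two parsings coincide.

The parsed points form a compact space, and forgetting the parsing is a continuous bijection from it to $T(\cW')$. Its inverse is therefore continuous. \qed

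\subsection{Proof of Proposition~\ref{prop:step}}
Let $D$ be the constant of Claim~\ref{clm:glue} for $\cW$. Fix integers
\[
Q\ge\max\{1/\delta,\;4(m+1),\;2^m\},\qquad s\ge\max\{2D/\delta,\;4m(m+1)(2D+m)\}.
\]
Below we will choose an $\eps>0$ that depends only on $m$, $\delta$, $Q$ and $s$. After that, $b$ will be a sufficiently large multiple of $s$, and $h=Qb$.

\subsubsection*{Typical names}
For a word $u$, let $\nu(u)$ be the probability that $u$ occurs at $0$ in the $f$-name. The process generated by the pair $(f_1,f)$ is ergodic and has zero entropy. By the Shannon--McMillan theorem and the ergodic theorem, for all large $h$ there is a set $\cG$ of pairs $(v,w)$ of words of length $h+1$ such that:
\begin{itemize}
\item $|\cG|\le e^{\eps h}$;
\item for each $(v,w)\in\cG$ the word $w$ occurs in $T(\cW)$, and each word $u$ with $|u|\le m$ occurs in $w$ a number of times that is within $\delta h$ of $\nu(u)h$;
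\item the pair $(\hat f_1(\omega)|_{[0,h]},\hat f(\omega)|_{[0,h]})$ lies in $\cG$ for all $\omega$ outside a set $\Omega_0$ with $\mu(\Omega_0)<\delta$.
\end{itemize}
Let $\Lambda=\cG\times\{h,h+1\}\times\{0,\ldots,m\}$. For $\alpha=((v,w),H,i)$, the body $P_\alpha$ will have length $H-b$. The last coordinate of $\alpha$ serves only to meet Definition~\ref{def:family}(3).

\subsubsection*{Random pieces}
Divide the domain of each piece into consecutive \emph{slots} of length $s$. When $H=h+1$, the last slot of the body has length $s+1$.

We begin by writing a draft. In each slot of the connector, put any word of $\cW^*$ of the right length. For $\alpha=((v,w),H,i)$, put in each slot of $P_\alpha$ a word of $\cW^*$ that agrees with the corresponding part of $w|_{[b,H)}$, except in its first $D$ and last $D$ places. Such words exist by Claim~\ref{clm:glue}(1).

Now treat all slots of all pieces independently. With probability $1-\delta$, a slot keeps its draft. With probability $\delta$ it is \emph{resampled}: it receives a uniformly random word of $\cW^*$ of the same length. Thus any given word of $\cW^*$ of that length ends up in the slot with probability at least $\delta2^{-s-1}$.

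\begin{claim}\label{clm:fail}
There is a $c>0$, depending only on $m$, $\delta$, $Q$ and $s$, such that the following holds for all large $h$. For each choice of $j,n,w_i,\alpha_i,a_i,q_i$ that satisfies the hypotheses of Definition~\ref{def:indep}, the conclusion fails with probability at most $e^{-ch}$.
\end{claim}

\begin{proof}
At time $t$, the \emph{$i$-th window} is the interval $q_i+a_it+[0,j)$ in the piece with index $\alpha_i$. Call $t\in[0,\tau)$ \emph{good} if
\begin{enumerate}
\item[(i)] each window lies in a slot and avoids the first $D$ and last $D$ places of that slot;
\item[(ii)] $|(q_i+a_it)-(q_{i'}+a_{i'}t)|>K_j$ whenever $i\ne i'$ and $\alpha_i=\alpha_{i'}$.
\end{enumerate}
For fixed $i$, the positions $q_i+a_it$ are distinct and lie in an interval of length at most $m\tau$. Each slot boundary rules out at most $2D+m$ positions, and at most $m\tau/s+2$ boundaries are relevant. So the number of times that violate (i) is at most
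\[
(m+1)(2D+m)\Big(\frac{m\tau}{s}+2\Big)\le\frac\tau4+2(m+1)(2D+m).
\]
A pair with $a_i=a_{i'}$ never violates (ii), by hypothesis (b). Any other pair violates it at most $2K_j+1$ times. Hence, for large $h$, there are at least $\tau/2$ good times.

At a good time, the windows use at most $m+1$ slots. A given slot is used at no more than $(m+1)(s+1)$ times. We can therefore greedily select at least
\[
\frac{\tau}{2(m+1)^2(s+1)}
\]
good times that use pairwise disjoint sets of slots.

Fix a selected time and a slot that it uses. By (ii), the windows in this slot start more than $K_j$ apart. Since $T(\cW)$ is $(L_j,K_j)$-mixing, some point of $T(\cW)$ shows the required words $w_i$ in these windows. By (i) and Claim~\ref{clm:glue}(1), so does some word of $\cW^*$ that has the length of the slot. Consequently, each selected time satisfies the conclusion of Definition~\ref{def:indep} with probability at least $(\delta2^{-s-1})^{m+1}$.

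These events depend on disjoint sets of slots, so they are independent. Since $\tau\ge h/(800m^2Q)$, the claim follows.
\end{proof}

Choose $\eps>0$ such that $(m+1)\eps<c$ and $\eps<\delta/(6s)$. We have $|\Lambda|\le2(m+1)e^{\eps h}$. So the number of choices in Claim~\ref{clm:fail} is at most a constant, depending only on $m$, times $h^{m+1}e^{(m+1)\eps h}$. By the union bound, the family is $m$-independent with probability tending to $1$ as $h\to\infty$.

Each body has at least $h/(2s)$ slots. By the Chernoff bound, the probability that more than a $2\delta$ fraction of them are resampled is at most $e^{-\delta h/(6s)}$. Thus, with probability tending to $1$, this happens in no body.

Fix a large $h$ and an outcome with both properties. For $\alpha=((v,w),H,i)$, the word $CP_\alpha$ then differs from $w|_{[0,H)}$ in at most
\begin{equation}\label{eq:change}
b+2D\,\frac hs+2\delta\,\frac hs\,(s+1)\le5\delta h
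\end{equation}
places.

Let $|u|\le m$, and consider a block $CP_\alpha$ of length $H$ in a point of $T(\cW')$. By~\eqref{eq:change}, the number of occurrences of $u$ that start in this block differs from $\nu(u)H$ by at most $\delta h+5m\delta h+m+2$. For large $h$ this is at most $10m\delta H$, which proves (2).

\subsubsection*{Painting a tower}
The transformation $S$ is aperiodic. By Alpern's version of the Rokhlin lemma~\cite{Alpern}, there is a measurable set $B$ of positive measure whose first return time $H(\omega)$ takes only the values $h$ and $h+1$. The \emph{columns} $\{S^t\omega:0\le t<H(\omega)\}$, for $\omega\in B$, partition $\Omega$ modulo a null set.

The sets $S^kB$, for $0\le k<h$, are disjoint and have the same return times as $B$. Replacing $B$ by one of them, we may assume that $\mu(B\cap\Omega_0)<\delta/h$. The columns based in $B\cap\Omega_0$ then have total measure at most $2\delta$.

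For $\omega\in B\setminus\Omega_0$, let $\alpha(\omega)=((v,w),H(\omega),0)$, where $(v,w)\in\cG$ is the pair of names of $\omega$. For $\omega\in B\cap\Omega_0$, use a fixed element of $\cG$ in place of $(v,w)$. Define
\[
f'(S^t\omega)=(CP_{\alpha(\omega)})(t)\qquad\text{for }\omega\in B,\ 0\le t<H(\omega).
\]
Almost all $f'$-names lie in $T(\cW')$, and~\eqref{eq:change} gives $\mu(f'\ne f)\le5\delta+2\delta$. This proves (1).

Finally, given $x\in T(\cW')$, find the block $CP_\alpha$ of its parsing that covers the origin. Write $\alpha=((v,w),H,i)$, let $t$ be the position of the origin in the block, and put $\Phi(x)=v(t)$. By Proposition~\ref{prop:conseq}(3), $\Phi$ is well defined and depends on finitely many coordinates. Extend it arbitrarily to all patterns on an interval $[-r,r]$ that contains these coordinates. Applied to $f'$-names, $\Phi$ recovers $f_1$ on every column based in $B\setminus\Omega_0$. This proves (3). \qed

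\subsection{Proof of Proposition~\ref{prop:dense}}
Put $K=K_j$. The \emph{$i$-th window} at time $t$ is now the interval $a_it-\lfloor j/2\rfloor+[0,j)$. It contains $a_it$.

By condition (1) there is an $R$ such that $x_i$ and $\sigma^kx_{i'}$ differ somewhere in $[-R,R]$ whenever $i\ne i'$, $a_i=a_{i'}$ and $|k|\le K$. Choose $m\ge\max\{j,|a_1|,\ldots,|a_n|\}$, and write $b=b_m$ and $\theta=\lfloor b/(16m)\rfloor$. We take $m$ so large that
\begin{itemize}
\item $R+K\le b/8$ and $\theta>2R$;
\item every $x_i$ that lies in $E_m$ also lies in $N$.
\end{itemize}
All pieces and cuts below belong to the $m$-th parsings. For $|t|\le\theta$, all the windows lie in $M=[-b/8,b/8]$.

Let $i<i'$ with $a_i=a_{i'}$. A \emph{link} between $i$ and $i'$ consists of a piece of $x_i$ and a piece of $x_{i'}$ that have the same index, that both meet $M$, and whose starting positions differ by at most $K$. Links are what can violate hypothesis (b) of Definition~\ref{def:indep}.

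\begin{claim}\label{clm:links}
Every link is of one of the following two kinds.
\begin{itemize}
\item A \emph{merge}: both points have an opening cut in $[-b/4,b/4]$, and the linked piece of $x_i$ lies in $(-R,\infty)$.
\item A \emph{split}: both points have a closing cut in $[-b/4,b/4]$, and the linked piece of $x_i$ lies in $(-\infty,R)$.
\end{itemize}
Moreover, all links are of the same kind and involve the same exponent.
\end{claim}

\begin{proof}
Suppose that the linked piece of $x_{i'}$ starts $k$ places to the right of that of $x_i$, where $|k|\le K$. If the piece of $x_i$ is a connector, let $J=[p,p')$ be the interval that it occupies. If it is a body, let $J=[p,p')$ be the interval occupied by it and its two neighboring connectors.

In both cases $p$ is an opening cut of $x_i$ and $p'$ is a closing cut of $x_i$. The positions $p+k$ and $p'+k$ are cuts of $x_{i'}$ of the same respective kinds, and $x_i$ agrees with $\sigma^kx_{i'}$ on $J$. So $J$ does not contain $[-R,R]$. Since $J$ meets $M$, either $-R<p\le b/8$ or $-b/8<p'\le R$. The first case is a merge and the second is a split.

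In particular, both points of a link lie in $E_m$, and hence in $N$. So both of their indices belong to $I$. Since $|I|\le3$, any two links have an index in common, and therefore involve the same exponent. The point with this common index has at most one cut in $[-b/4,b/4]$, because cuts are at least $b$ apart. So one of the two links cannot be a merge while the other is a split.
\end{proof}

If there are links, let $a$ be their common exponent. Let $\Theta$ be the set of times $t$ with $\theta/2\le|t|\le\theta$ and
\[
at<0\ \text{ if the links are merges},\qquad at>0\ \text{ if they are splits}.
\]
If there are no links, take the positive times in this range. In every case $\Theta$ is an interval of at least $\theta/2$ times. If there are links, then $|at|>R$ for $t\in\Theta$, and $at$ lies on the side of the origin opposite to the linked pieces of Claim~\ref{clm:links}. Thus, for $t\in\Theta$ and $i<i'$ with $a_i=a_{i'}$, the pieces of $x_i$ and $x_{i'}$ that contain $a_it$ do not form a link.

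Each $x_i$ has at most one cut in $M$, and the $i$-th window straddles this cut at no more than $m$ times. Remove these times from $\Theta$, and break $\Theta$ wherever a window passes a cut. Since $n\le m$, we are left with at most $m+1$ intervals, and during each of them every window stays in a single piece. As $\theta\ge b/(32m)\ge31m^2$, one of these intervals has length at least
\[
\frac{\theta/2-m^2}{m+1}\ge\frac{\theta}{8m}\ge\frac{b}{256m^2}\ge\tau.
\]
Let $t_0$ be its first time. Let $\alpha_i$ be the index of the piece of $x_i$ that contains the $i$-th window at time $t_0$, and let $q_i$ be the position of the window in that piece.

Hypothesis (a) of Definition~\ref{def:indep} holds by the choice of the interval. If $\alpha_i=\alpha_{i'}$ and $a_i=a_{i'}$, then $|q_i-q_{i'}|$ is the distance between the starting positions of the two pieces. These pieces meet $M$ and do not form a link, so the distance exceeds $K$. Thus (b) holds as well. By $m$-independence, there is a time $t\in[t_0,t_0+\tau)$ at which the $i$-th window of $x_i$ shows $w_i$, for every $i$. \qed

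\subsection{Proof of Proposition~\ref{prop:icc}}
The random markers, the switching element and the two sizes of blocks in this proof are taken from~\cite{FTV}. We add labels. They allow every choice to be a function of the centers and their labels, so that two distinct configurations must differ at a large block.

We may assume that $e\in W$. Put $V=WZ$ and $F=VZ'V^{-1}$. The set $F$ is symmetric and contains $W$ and $Z'$. Let $\cU$ be the set of restrictions to $V$ of the points of $\cP$. A \emph{marking} is a map $s\colon G\to\cU\sqcup\{\varnothing\}$ such that no two distinct elements with $s\ne\varnothing$ are $F$-close.

\begin{claim}\label{clm:marking}
There are a finite symmetric set $Y\supseteq F$ and markings $s_\lambda$, for $0\le\lambda\le|Y|^{50}$, with the following property. If $g,g'\in Y^9$, $(g,\lambda)\ne(g',\lambda')$ and $u,u'\in\cU$, then there is an $a\in Y$ with $s_\lambda(ga)=u$ and $s_{\lambda'}(g'a)=u'$.
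\end{claim}

\begin{proof}
For $x\in F^2\setminus\{e\}$ and $y\in F^2$, the set of $\gamma$ with $\gamma^{-1}x\gamma=y$ is empty or is a coset of the centralizer of $x$. This centralizer has infinite index. By Neumann's lemma~\cite{Neumann}, finitely many cosets of subgroups of infinite index cannot cover $G$. So there is a $\gamma$ such that $\gamma^{-1}x\gamma\notin F^2$ for all $x\in F^2\setminus\{e\}$.

Let $Y_0\supseteq F$ be a large finite set, and let $Y$ be the union of $Y_0$, $Y_0\gamma$ and their inverses. Choose the markings independently, each as follows. Give every $a\in G$ an independent uniform number $\xi_a\in[0,1]$ and an independent uniform element $u_a\in\cU$. Put $s_\lambda(a)=u_a$ if $\xi_a$ is the strict maximum of $\xi$ on $aF$, and put $s_\lambda(a)=\varnothing$ otherwise. Each value in $\cU$ has probability $1/(|F||\cU|)$. The values at a set of elements, no two of which are $F^2$-close, are independent.

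Fix $g,g',\lambda,\lambda',u,u'$. Call $a\in Y$ \emph{separating} if $\lambda\ne\lambda'$, or if $ga$ and $g'a$ are not $F^2$-close. If $a\in Y_0$ is not separating, then $g\ne g'$ and $a^{-1}g^{-1}g'a\in F^2\setminus\{e\}$, so $a\gamma$ is separating. Hence at least $|Y_0|/2\ge|Y|/8$ elements are separating.

Say that distinct elements $a$ and $a'$ conflict if one of $ga,g'a$ is $F^2$-close to one of $ga',g'a'$. Each element conflicts with at most $4|F^2|$ others. So we can select at least $|Y|/(32|F^2|+8)$ separating elements with no conflicts. For the selected $a$, the events $\{s_\lambda(ga)=u,\ s_{\lambda'}(g'a)=u'\}$ are independent, and each has probability $(|F||\cU|)^{-2}$.

The probability that none of them occurs is exponentially small in $|Y|$. The number of choices of $g,g',\lambda,\lambda',u,u'$ is polynomial in $|Y|$. The claim follows by the union bound, once $Y_0$ is large enough.
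\end{proof}

Let $p\in\cP(Y^{22},Y^{50})$. We define $\psi(p)$ in four steps. Each step is a local rule that commutes with translations, so $\psi$ is continuous and equivariant.

\subsubsection*{Colors}
Fix an ordering of $Y^{22}$. For $g\in G$, let $c$ be the center for which $c^{-1}g$ lies in $Y^{22}$ and comes first in this ordering. Give $g$ the color $(c^{-1}g,p(c))$.

Distinct $Y^4$-close elements have different colors. Indeed, if they had the same color, their centers would be distinct, $Y^{48}$-close and equally labeled. Fix an ordering of the finitely many colors.

\subsubsection*{Blocks}
The \emph{large blocks} are the sets $cY^{11}$, where $c$ is a center. They are pairwise disjoint. Go through the colors in order. For each $d$ of the current color, declare $dY^2$ to be a \emph{small block} if it is disjoint from the large blocks and from the small blocks of earlier colors. Small blocks of the same color are disjoint as well. At the end, every set $gY^2$ meets a block.

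\subsubsection*{Planting}
In a large block $cY^{11}$, mark each $cg$, for $g\in Y^{10}$, with $s_{p(c)}(g)$. In a small block $dY^2$, mark each $dg$, for $g\in Y$, with $s_0(g)$. Mark all other elements with $\varnothing$. If $k$ carries a mark from $\cU$, then $kF$ lies in the block of $k$. Hence the result is a marking.

For every $k$ that carries a mark $u\in\cU$, set $q(kv)=u(v)$ for $v\in V$. Set $q=0$ elsewhere. By the choice of $F$, elements of different sets $kV$ are never $Z'$-close. So $q$ is a well-defined labeled packing for $(Z,Z')$.

\subsubsection*{Saturating}
Go through the colors again. Make each $g$ of the current color a center if it is not yet $Z$-close to a center, and give it the least label not used in $gZ'$. Such a label exists, since $gZ'$ contains only $|Z'|-1$ other elements. Distinct elements of the same color are not $Z'$-close, so these choices do not interfere. The result is $\psi(p)\in\cP$.

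If $k$ is marked with $u$, then every element of $kW$ is already $Z$-close to a center of $q$ in $kV$. So no center is added in $kW$, and $k^{-1}\psi(p)$ agrees with $u$ on $W$.

\medskip
It remains to check the property of $\psi$. Let $p\ne p'$, and let $u$ and $u'$ be the restrictions of $x$ and $x'$ to $V$. By symmetry, we may assume that $p$ has a center $c$, with label $\lambda$, such that $p'(c)\ne\lambda$. The set $cY^2$ meets a block of $p'$.
\begin{itemize}
\item If this is a small block $dY^2$, then $d\in cY^4$. Put $g=c^{-1}d$, $g'=e$ and $\lambda'=0$. Then $\lambda\ne\lambda'$.
\item If this is a large block $c'Y^{11}$, then $c\in c'Y^{13}$, so there is a $d\in cY^4\cap c'Y^9$. Put $g=c^{-1}d$, $g'=(c')^{-1}d$ and $\lambda'=p'(c')$. If $g=g'$, then $c=c'$, and so $\lambda\ne\lambda'$.
\end{itemize}
In both cases $g,g'\in Y^9$ and $(g,\lambda)\ne(g',\lambda')$. For $a\in Y$, the element $da$ is marked with $s_\lambda(ga)$ in the construction of $\psi(p)$, and with $s_{\lambda'}(g'a)$ in that of $\psi(p')$. By Claim~\ref{clm:marking}, there is an $a$ for which these marks are $u$ and $u'$. The element $k=da$ has the required property. \qed

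\end{document}
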